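\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dw}{d_{\omega}}

\begin{document}

\title{Gaussian fluctuations of first-passage percolation\\ on uniform random quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give i.i.d.\ lengths to the edges of a uniform rooted plane quadrangulation with $n$ faces, with an arbitrary non-degenerate law supported in a compact subset of $(0,\infty)$. We prove that the largest difference between the resulting metric and a suitable multiple of the graph metric is $n^{1/8+o(1)}$. For two typical vertices, the difference satisfies a central limit theorem, with a variance proportional to their distance. The proof is a multiscale argument based on the Cori--Vauquelin--Schaeffer and Miermont bijections.
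\end{abstract}

\section{Introduction}

\subsection{Context}

Large random plane maps are a model of two-dimensional random geometry whose first-order behavior is now well understood. A plane map is a finite connected graph drawn without crossings on the sphere, seen up to deformation. It is a \emph{quadrangulation} if all its faces have degree $4$, and it is \emph{rooted} if an oriented edge is distinguished. Let $Q_n$ be uniform among rooted quadrangulations with $n$ faces, and let $d$ be its graph metric. Le~Gall \cite{LG13} and Miermont \cite{Mi13} proved that $(V(Q_n),(9/8n)^{1/4}d)$ converges in distribution to a random compact metric space, the \emph{Brownian map}.

One aspect of the universality of this limit is that different natural metrics carried by the same random map become proportional at large scales. Bettinelli, Jacob and Miermont \cite{BJM} showed that the Ambj{\o}rn--Budd bijection \cite{AB} distorts distances by $o(n^{1/4})$, and deduced the scaling limit of uniform maps with $n$ edges. Curien and Le~Gall \cite{CLG} proved a statement of the same kind for local modifications of the metric of triangulations, including \emph{first-passage percolation}. Their work was extended by Leh\'ericy \cite{Le} to quadrangulations and general maps, and by Stufler \cite{St} to simple triangulations.

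We will use Leh\'ericy's result, which reads as follows. Fix $\kappa\geqslant1$ and give the edges of $Q_n$ i.i.d.\ weights in $[1,\kappa]$. The \emph{cost} of a path is the sum of the weights of its edges, and $\dw(u,v)$ is the least cost of a path from $u$ to $v$. Then there is a constant $\mu\in[1,\kappa]$, depending on the law of the weights, such that
\begin{equation}\label{eq:lln}
n^{-1/4}\max_{u,v\in V(Q_n)}\big|\dw(u,v)-\mu\,d(u,v)\big|\xrightarrow[n\to\infty]{P}0 .
\end{equation}

All these results are laws of large numbers, and they come without a rate. The size and the law of the error are the central questions of first-passage percolation. On $\mathbb Z^2$, the fluctuations at distance $r$ are conjectured to be of order $r^{1/3}$ and non-Gaussian, while for general weights the known bounds on the variance are of order $\log r$ and $r/\log r$; see \cite{ADH}. Diffusive behavior is known in geometries that confine geodesics, such as thin cylinders \cite{CD} and hyperbolic groups \cite{BM}.

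In the present paper, we answer both questions for random quadrangulations. The fluctuation exponent is $1/2$ and the limit is Gaussian, although the underlying space scales to a two-dimensional sphere. To our knowledge, no rate of convergence in \eqref{eq:lln} was previously available. The proof has two ingredients:
\begin{enumerate}[($i$)]
\item A quantitative form of the confluence of geodesics \cite{LG10,BG}, valid for paths that are only approximately geodesic. It shows that an optimal path follows a graph geodesic, apart from a few changes of route.
\item A decomposition of the map into independent layers, along which the cost of such a path is close to a sum of i.i.d.\ variables.
\end{enumerate}
A bound on the error at one scale makes optimal paths approximately geodesic. Then ($i$) and ($ii$) give a better bound at a larger scale, and we iterate.

Several ideas are borrowed. Leftmost geodesics and re-rooting were used to compare two metrics in \cite{BJM}. The two-source bijection behind ($i$) is due to Miermont \cite{Mi09}, who used it to prove the uniqueness of typical geodesics. Our layers are a labeled-tree version of Krikun's skeleton decomposition \cite{Kr}, on which \cite{CLG,Le} are based. Passing from a qualitative statement to a small polynomial rate, and then to the optimal one, is a familiar scheme in stochastic homogenization \cite{AKM}.

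\subsection{Main results}

The law of the weights is an arbitrary probability measure on $[1,\kappa]$. By scaling, this covers every law with compact support in $(0,\infty)$.

\begin{theorem}\label{thm:rate}
For every $\varepsilon>0$ and $A>0$,
\[
P\Big(\max_{u,v\in V(Q_n)}\big|\dw(u,v)-\mu\,d(u,v)\big|>n^{1/8+\varepsilon}\Big)=O(n^{-A}).
\]
\end{theorem}

\begin{theorem}\label{thm:clt}
Let $D_n$ and $D_n^\omega$ be the distances for $d$ and $\dw$ between the root vertex of $Q_n$ and a uniformly chosen vertex. If the weights are not constant, there exists $\sigma\in(0,\infty)$ such that
\[
\left(\Big(\frac{9}{8n}\Big)^{1/4}D_n\,,\ \frac{D_n^\omega-\mu D_n}{\sqrt{D_n}}\right)\xrightarrow[n\to\infty]{(d)}(\Delta,\sigma G),
\]
where $\Delta$ is the distance between two uniform points of the Brownian map, and $G$ is a standard Gaussian variable independent of $\Delta$. Moreover, $E[(D_n^\omega-\mu D_n)^2]/E[D_n]=\sigma^2+O(n^{-c})$ for some $c>0$.
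\end{theorem}

Note that the centering is exactly $\mu D_n$: there is no deterministic correction at the scale of the fluctuations. The two theorems together identify the order of the error in \eqref{eq:lln}.

\begin{corollary}
If the weights are not constant, then
\[
\frac{1}{\log n}\,\log\max_{u,v\in V(Q_n)}\big|\dw(u,v)-\mu\,d(u,v)\big|\xrightarrow[n\to\infty]{P}\frac18 .
\]
\end{corollary}

The proof uses that $\dw$ and $d$ are bi-Lipschitz equivalent. We therefore do not treat unbounded weights, nor the metrics induced by the Tutte and Ambj{\o}rn--Budd bijections. The constants $\mu$ and $\sigma$ are not explicit.

Section~\ref{sec:bij} presents the two bijections and the estimates that we draw from them. Section~\ref{sec:slack} studies approximate geodesics, and does not involve the weights. Theorem~\ref{thm:rate} is proved in Section~\ref{sec:multi} and Theorem~\ref{thm:clt} in Section~\ref{sec:clt}, except for the positivity of $\sigma$, which is left to Section~\ref{sec:pos}. The letters $c,C$ denote positive constants that may change from line to line. We omit integer parts.

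\section{Cori--Vauquelin--Schaeffer and Miermont bijections}\label{sec:bij}

\paragraph{The Cori--Vauquelin--Schaeffer bijection}
We refer to \cite{CS,LGM} for the facts recalled in this paragraph. Under $\PP$, let $T$ be a Galton--Watson plane tree with offspring law $(2^{-j-1})_{j\geqslant0}$, with root vertex $y$ and $|T|$ edges. Its vertices carry labels $h$, with $h(y)=0$ and with i.i.d.\ increments along the edges, uniform in $\{-1,0,1\}$. We call $h$ the \emph{depth}; it is the opposite of the usual label.

The \emph{successor} of a corner is the next corner, in cyclic contour order, whose depth is larger by one. The successor of the deepest corners is an extra vertex $x$, of depth $1+\max h$. Joining every corner to its successor gives a quadrangulation $Q$ with $|T|$ faces, in which $d(v,x)=h(x)-h(v)$. We set $D=d(x,y)=h(x)$. Edges of $Q$ correspond to corners of $T$, so we regard the weights as attached to the corners.

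We have $\PP(|T|=n)\asymp n^{-3/2}$. Under $\PP_n=\PP(\,\cdot\mid|T|=n)$, the map $Q$ is distributed as $Q_n$, the vertex $x$ is uniform, and the edge drawn from the first corner of $y$ is the root edge, up to orientation. The moment bounds on the label process in \cite{LGM} and Kolmogorov's chaining give, for every $p\geqslant2$,
\begin{equation}\label{eq:holder}
\PP_n\big(h\text{ oscillates by more than $u$ on some $N$ consecutive corners}\big)\leqslant C_p\Big(1+\frac nN\Big)\Big(\frac{N\wedge n}{u^4}\Big)^p .
\end{equation}

The \emph{ray} of a corner is the chain of its iterated successors. It is the leftmost geodesic to $x$ with the given first edge \cite[Lemma~2]{BJM}. We write $\gamma$ for the ray of the first corner of $y$, and $\gamma(t)$ for its corner, or vertex, of depth $t$.

The \emph{slack} of a path from $u$ to $v$ is its length minus $h(v)-h(u)$. It is nonnegative and additive, and the depth never decreases by more than $s/2$ along a path of slack at most $s$. The slack of a vertex $v$ is $d(y,v)-h(v)=d(y,v)+d(v,x)-D$.

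\paragraph{Lines and forests}
\emph{Line $t$} is the set of vertices of $T$ of depth $t$ whose strict ancestors all have depth less than $t$. Let $Z_t$ be its cardinality, so that $Z_t\geqslant1$ if and only if $t<D$. To \emph{cut} a tree at depth $t$ is to remove the strict descendants of this line. Let $\cF_t$ be generated by $T$ cut at depth $t$, together with the weights of its corners that are not on line $t$. Given $\cF_t$, the subtrees rooted on line $t$ are independent copies of $T$.

By a \emph{forest}, we mean a cyclic or $\mathbb Z$-indexed sequence of independent copies of $T$, in which a root with $j$ children has $j+1$ corners. It is made into a weighted plane graph by the successor rule, and depths in a forest are measured from its roots.

Depths vary by at most one along the contour. Hence the corners of the forest of line $t$ have their successors in this forest or at $x$, and the other corners have their successors in the cut tree. Therefore \emph{line $t$ separates $Q$ into an upper part, which is $\cF_t$-measurable, and the graph of the forest of line $t$}.

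A forest will always have a distinguished root, of index $0$. In a forest, $\gamma$ denotes the ray of the first corner of this root, and each line $t$ is indexed in contour order so that $\gamma(t)$ has index $0$. We let $J(u)$ be the largest interval of corners of depth less than $u$ that contains the first corner of $\gamma$. A corner of depth less than $u$ lies in $J(u)$ if and only if its ray passes through the corner $\gamma(u)$. We use the same notation in $T$ itself.

\begin{lemma}\label{lem:gw}
\begin{enumerate}[(i)]
\item We have $\PP(Z_t\geqslant1)=2/((t+1)(t+2))$, and $(Z_t)$ is a martingale.
\item We have $\sum_t\PP(Z_t=z)\sim cz^{-3/2}$. For $z\geqslant1$ and $w$ large, the probability that $(Z_t)_{t\geqslant1}$ visits $[z,z+w]$ is at least $cw/(z+w)^2$.
\item Let $u,N\geqslant1$ and $t_0\geqslant m\geqslant1$. The probability that $1\leqslant Z_t\leqslant um^2$ for more than $CN\sqrt u$ values of $t\in t_0+m\mathbb N$ is at most $C2^{-N}m^{-2}$.
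\end{enumerate}
\end{lemma}

\begin{proof}
For $a\geqslant1$, let $f_t=1-2/((t+a)(t+a+1))$. This is the solution, found in \cite{BDG}, of
\[
f_t=\big(2-\tfrac13(f_{t-1}+f_t+f_{t+1})\big)^{-1},\qquad t\geqslant1 .
\]
Applying this relation generation by generation in the finite tree $T$ gives $\EE[\xi^{Z_t}]=f_t$, where $\xi=f_0$. Taking $a=1$ and $a\to\infty$ gives (i). Next,
\[
\sum_{t\geqslant0}\big(1-\EE[\xi^{Z_t}]\big)=\frac2a=\frac12\Big(1-\xi+\sqrt{(1-\xi)(9-\xi)}\Big),
\]
which gives the first part of (ii). Thus the expected number of visits to $[z,z+w]$ is at least $cw(z+w)^{-3/2}$. By (i), the expected extinction time from a state in this interval is at most $C(z+w)^{1/2}$, and the second part follows. Finally, from a state at most $um^2$, the process dies within time $2m\sqrt u$ with probability at least $1/2$. This gives (iii).
\end{proof}

In a forest, $J(u)$ cannot extend beyond a tree that reaches depth $u$. Hence, by (i),
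\begin{equation}\label{eq:margin}
P\big(J(u)\text{ meets a tree of index }|i|>W\big)\leqslant2e^{-cW/u^2}.
\end{equation}

\paragraph{The Miermont bijection}
Consider a quadrangulation with $n$ faces, two vertices $x,y$ at distance $D$, and an integer $0<a<D$. Set
\[
\ell(v)=\min\big(d(v,y)-a,\ d(v,x)-D+a\big).
\]
Miermont \cite[Section~2]{Mi09} associates with these data a plane map with $n$ edges and two faces $f_x,f_y$. Its vertices are those of the quadrangulation other than $x$ and $y$, and $\ell$ varies by at most one along its edges. This map is a cycle with trees grafted on both sides, and the minimum of $\ell$ on the cycle is $0$. The construction is a bijection onto the set of all such labeled maps.

The quadrangulation is recovered by joining, inside each face, every corner to the next corner with smaller label, or to $x$ or $y$ if there is none. The resulting successor chains are the leftmost paths along which $\ell$ decreases. We have $\ell(v)=d(v,x)-D+a$ if $v$ is incident to $f_x$, and $\ell(v)=d(v,y)-a$ if $v$ is incident to $f_y$.

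Return to $Q$ under $\PP$, and consider the rays of all corners of the vertices of slack at most $s$ and depth at most $t$. For $u>t$, let $\cN(t,s,u)$ be the number of corners of depth $u$ through which these rays pass. It is nondecreasing in $t$ and nonincreasing in $u$, and it vanishes for $u\geqslant D$. Since $\gamma$ is one of these rays, $\cN(t,s,u)=1$ means that all the corners under consideration lie in $J(u)$.

\begin{proposition}\label{prop:two}
Let $s\geqslant1$, let $\lambda$ be large, and let $r\geqslant\lambda s$. Then
\begin{equation}\label{eq:one}
\sum_{t\geqslant0}\PP\big(D>t+2r,\ \cN(t,s,t+2\lambda s)\geqslant2\big)\leqslant C\lambda^{-1/4}r^{-1}.
\end{equation}
Moreover, for all $t\geqslant0$ and $K\geqslant1$,
\begin{equation}\label{eq:few}
\PP\big(\cN(t,s,t+4s)>K\big)\leqslant Ce^{-cK}s^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply the Miermont bijection with $a=t+s$. Call a corner of $f_x$ \emph{low} if it belongs to a vertex of the cycle with label at most $s$.

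Let $v$ have slack at most $s$ and depth at most $t$. Then $d(v,y)-a\leqslant0<d(v,x)-D+a$, so $v$ is not incident to $f_x$. Take a ray from $v$, and consider its first edge that lies in $f_x$. The origin $p$ of this edge is on the cycle, and $2\ell(p)$ is the slack of $p$, which is at most $s$. So this edge is drawn from a low corner.

From there on, the ray is the successor chain of that corner in $f_x$. Indeed, this chain takes at each vertex the leftmost edge that decreases $\ell$. This edge decreases $d(\cdot,x)$, and every edge that decreases $d(\cdot,x)$ at that vertex also decreases $\ell$. Consequently, $\cN(t,s,a+u)$ is at most the number of contour intervals of $f_x$, with labels larger than $-u$, that are needed to cover the low corners.

Let $\mathbb M$ give weight $12^{-n}/(2|\mathrm{Aut}|)$ to each unrooted triple $(Q,x,y)$ with $n$ faces and $x\neq y$. The density of $\PP$ with respect to $\mathbb M$ is the degree $\deg y$ of $y$ in $T$. We have
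\[
\sum_t\mathbb M[(\deg y)^2;D>t+r]=\sum_t\EE[\deg y;D>t+r]\leqslant C/r .
\]
By the Cauchy--Schwarz inequality, a bound $C\theta/r$ on a sum over $t$ under $\mathbb M$, for events contained in $\{D>t+r\}$, thus gives the bound $C\sqrt\theta/r$ under $\PP$.

A sum over $t$ under $\mathbb M$ is a sum over labeled two-face maps. We bound it from above by rooting the cycle at a vertex with label $0$. The labeled trees have total weight $2$. Hence each nonnegative path of cycle labels, of length $L$, gets weight $(4/12)^L=3^{-L}$, and the grafted trees are independent copies of $T$.

Call \emph{branch} a tree hanging from the cycle in $f_x$ by a single edge. If $D>a+r$, some branch reaches label $-r$, and we sum over the choice of such a branch. For a branch attached at label $u$, this has probability at most $C(r+u)^{-2}$. The chosen branch splits the cycle into two nonnegative paths from $0$ to $u$, along which the other branches keep their law. Such paths have total weight $3$, the Green function of the walk with uniform steps in $\{-1,0,1\}$ killed at $-1$. After normalization, each path is this walk conditioned to stay nonnegative, stopped at its last visit to $u$. So an event contained in $\{D>a+r\}$ has total mass at most
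\begin{equation}\label{eq:mass}
C\sum_{u\geqslant0}(r+u)^{-2}\,P_u(\text{event}),
\end{equation}
where $P_u$ refers to two independent conditioned walks with their branches. The conditioned walk reaches $b$ from below in expected time $O(b^2)$. From $b>s$, it returns to $[0,s]$ with probability $(s+1)/(b+1)$.

Take $b=\lambda^{1/2}s$. The terms $u\leqslant b$ contribute $O(\lambda^{-1/2}/r)$ to \eqref{eq:mass}. Let $u>b$. With probability $1-O(\lambda^{-1/2})$, neither walk returns to $[0,s]$ after hitting $b$, and no branch attached before these hitting times reaches $-\lambda s$. The low corners then lie in a single interval with labels larger than $-\lambda s$. This proves \eqref{eq:one}.

For \eqref{eq:few}, take $r=2s$, extend both walks forever, and reveal the branches one at a time. From any low corner, with conditional probability at least $c$, the walk hits $2s+1$ before any further branch reaches $-2s$, and then never returns to $[0,s]$. So the number of intervals needed has a geometric tail, and
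\[
\sum_{t'}\PP\big(\cN(t',s,t'+3s)>K\big)\leqslant Ce^{-cK}/s .
\]
We conclude because $\cN(t,s,t+4s)\leqslant\cN(t',s,t'+3s)$ for every $t'\in[t,t+s]$.
\end{proof}

\section{Comparing paths of small slack with rays}\label{sec:slack}

An event is \emph{$(W,u)$-local} if it only depends on the trees of index $|i|\leqslant W$, cut at depth $u$. It then has the same probability in all forests with more than $2W$ trees. The next two lemmas hold in any such forest, for paths that stay in the forest. The parameter $\lambda$ is always large.

\begin{lemma}\label{lem:funnel}
Let $s,\delta\geqslant1$, $t\geqslant\lambda\delta$, $u=t+4\lambda s$ and $W>\delta^2$. There is a $(W,u)$-local event of probability at least $1-C\lambda^{-1/4}-Ce^{-cW/u^2}$ on which $J(u)$ only meets trees of index $|i|\leqslant W$, and on which the following holds for every path of slack at most $s$ that starts at a root of index $|i|\leqslant\delta^2$.
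\begin{enumerate}[(i)]
\item If the path ends at depth at most $t$, all corners of its endpoint lie in $J(t+3\lambda s)$.
\item If the path ends on line $t$, its endpoint has index $|i|\leqslant(\lambda^2s)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $J=J(t+3\lambda s)$. Say that a root has property $(*)$ if every path of slack at most $s$ from this root, staying at depth at most $t+s$, only visits vertices whose corners all lie in $J$. This implies (i) for paths from that root.

An edge joins a corner to its successor, and the corners in between are less deep than the successor. So if a vertex of depth at most $t+s$ has all its corners in $J$, each of its edges joins two corners of $J$. Hence $(*)$ can be checked step by step, by looking only at the trees that meet $J(u)$, cut at depth $u$. Suppose that a tree of index in $[1,W]$ and a tree of index in $[-W,-1]$ reach depth $u$. Then the validity of $(*)$, and the indices of the vertices of line $t$ with a corner in $J$, are $(W,u)$-local. It is thus enough to work in the infinite forest.

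Let $\beta$ be the probability that there are two such trees and that root $0$ fails $(*)$. Take $r$ large and apply this to the forest of a line $t_0$ of $T$, on the event $Z_{t_0}\geqslant r^2$. Failure of $(*)$ forces $\cN(t',s,t'+2\lambda s)\geqslant2$, where $t'=t_0+t+s$. Independently, with probability at least $c$, the other trees ensure that $D>t'+2r$. We have $\sum_{t_0}\PP(Z_{t_0}\geqslant r^2)\geqslant c/r$ by Lemma~\ref{lem:gw}, so \eqref{eq:one} gives $\beta\leqslant C\lambda^{-1/4}$. This bound is uniform in $W$. Hence, in the infinite forest, root $0$ has $(*)$ with probability $1-O(\lambda^{-1/4})$.

With probability $1-O(\lambda^{-2})$, no tree of index $|i|\leqslant\delta^2+1$ reaches depth $\lambda\delta$. In that case, the two roots $\pm(\delta^2+1)$ define the same interval $J$ as root $0$, and the rays $\gamma^\pm$ of their first corners meet by depth $\lambda\delta$. By translation invariance, we may also assume that both roots have $(*)$.

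Take a path as in $(*)$ from a root between them, and extend it by the ray of some corner of its endpoint. By planarity, the extended path meets $\gamma^-\cup\gamma^+$ at a vertex $p$ of depth at most $\lambda\delta$. If $p$ is on the original path, replace the part before $p$ by a piece of $\gamma^\pm$. This does not increase the slack, so the corner lies in $J$. If $p$ is on the extension, the corners of $p$ lie in $J$. Then the extension passes through $\gamma(t+3\lambda s)$, and again the corner lies in $J$. This proves (i). Point (ii) follows from \eqref{eq:margin}, applied to the forest of line $t$.
\end{proof}

Since the slack is additive, it is much smaller than $s$ on most short pieces of a path. This forces the path to come much closer to $\gamma$ than distance $s$.

\begin{lemma}\label{lem:touch}
Let $s\geqslant1$, $j\geqslant\lambda^4s$ and $W\geqslant j^2$. There is a $(W,3j)$-local event of probability at least $1-C\lambda^{-1/4}-Ce^{-cW/j^2}$ on which the following holds. Every path of slack at most $s$ that starts at a root of index $|i|\leqslant(\lambda^2s)^2$ and ends at depth at least $2j$ passes within distance $C(\lambda+\lambda^9s^3/j^2)$ of $\gamma(a)$, for some $a\in[j,2j]$.
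\end{lemma}

\begin{proof}
As before, the properties that we use can be read on the trees meeting $J(3j)$, so we work in the infinite forest. Set $s_0=s$ and $s_{l+1}=\lceil\lambda^4s_ls/j\rceil$. Given $a_0\in[j,3j/2]$, set $a_{l+1}=a_l+\lambda^3s_l$. Call $a_0$ \emph{good} if the conclusions of Lemma~\ref{lem:funnel} hold in the following three cases:
\begin{itemize}
\item in the whole forest, with $(s,\delta,t)=(s_0,\lambda^2s_0,a_0)$;
\item for $l=0,1$, in the forest of line $a_l$, with $(s,\delta,t)=(s_{l+1},\lambda^2s_l,\lambda^3s_l)$.
\end{itemize}
By Markov's inequality, at least half of the values of $a_0$ are good with probability $1-O(\lambda^{-1/4})$.

Take a path as in the statement, and let $\varsigma(a)$ be its slack up to its last visit to line $a$. This function is nondecreasing and bounded by $s$. So for all but a fraction $O(1/\lambda)$ of the values of $a_0$, we have $\varsigma(a_{l+1})-\varsigma(a_l)\leqslant s_{l+1}$ for $l=0,1$. Choose a good $a_0$ with this property. By (ii), the last visit to line $a_l$ has index $|i|\leqslant(\lambda^2s_l)^2$, first for $l=0$ and then for $l=1$. By (i), the last visit to line $a_2$ is within distance $3\lambda s_2$ of $\gamma(a_2+3\lambda s_2)$. Finally, $s_2\leqslant2+\lambda^8s^3/j^2$.
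\end{proof}

The events above fail with a probability that is only polynomially small. The next lemma allows us to locate a path again after such a failure. It is essential that the locations do not depend on the forest below them.

\begin{lemma}\label{lem:cover}
Let $s,t\geqslant1$ and let $K$ be large. There is an $\cF_t$-measurable set of at most $5K$ vertices of line $t$, called \emph{centers}, with the following property. Outside an event of $\PP$-probability $Ce^{-cK}s^{-2}$, every vertex of line $t$ with slack at most $s$ is within $K^7s^2$ indices of a center.
\end{lemma}

\begin{proof}
Let $\Sigma(s)$ be the set of vertices of line $t$ such that the ray of their first corner contains a vertex of slack at most $s$ and depth at most $t+s$. Outside an event of probability $Ce^{-cK}s^{-2}$, two properties hold. First, $\cN(t+s,s,t+5s)\leqslant K$, by \eqref{eq:few}. Second, among any $Ks^2$ consecutive trees of line $t$, one reaches depth $t+5s$; here we use $\EE[Z_t]=1$. Then
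\begin{equation}\label{eq:sigma}
\Sigma(s)\text{ is covered by $K$ intervals of at most $Ks^2$ indices each.}
\end{equation}

Let $V$ be the set of vertices of line $t$ that can be reached from $y$ by using paths in the upper part, of total slack at most $s$, and at most $K$ jumps along the line, each of at most $K^2s^2$ indices. This set is $\cF_t$-measurable.

Under \eqref{eq:sigma}, every vertex of line $t$ with slack at most $s$ belongs to $V$. Indeed, take a shortest path from $y$ to this vertex. All its visits to the line are in $\Sigma(s)$. Each of its excursions into the forest separates from $x$ one of the two arcs of the line between its endpoints. So the excursion meets the rays from that arc, and the arc is contained in $\Sigma(s)$. Thus both endpoints lie in the same component of the union of the $K$ intervals. It now suffices to jump, in each component that we enter, to the last visit of the path to that component.

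Conversely, fix $v\in V$. The jumps leading to $v$ pass over $O(K^3s^2)$ trees. Given $\cF_t$, with probability at least $1/2$, none of them goes deeper than $CK^{3/2}s$ below the line. Each jump can then be replaced by two pieces of rays, and $v$ has slack at most $K^3s$.

Suppose that $V$ contains $5K$ vertices that are pairwise more than $K^7s^2$ indices apart. With conditional probability at least $1/3$, more than $K$ of them belong to $\Sigma(K^3s)$, so that \eqref{eq:sigma} fails with $K^3s$ in place of $s$. This situation therefore has probability at most $Ce^{-cK}s^{-2}$, and we choose no center when it occurs. Otherwise, we take for centers a maximal family of vertices of $V$ that are pairwise more than $K^7s^2$ indices apart.
\end{proof}

\section{Multiscale estimates and the rate of convergence}\label{sec:multi}

\subsection{Accuracy}

Let $\nu\in[1/2,2\kappa]$ be a trial value of the time constant. We say that $Q$ is \emph{$(k,\eta)$-accurate} if
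\begin{equation}\label{eq:acc}
|\dw(u,v)-\nu d(u,v)|\leqslant\eta\,(k+d(u,v))
\end{equation}
for all vertices $u,v$. The parameter $\eta$ is always small. In an accurate map, a cheap path is close to a path of small slack.

\begin{lemma}\label{lem:straight}
Let $\pi$ be a path from $u$ to $v$ of cost at most $\nu H+e$, where $H=h(v)-h(u)\geqslant k$ and $e\geqslant0$. Assume \eqref{eq:acc} for all pairs of vertices of $\pi$. Then there is a path $\tilde\pi$ from $u$ to $v$, of slack at most $C(e+k+\eta H)$, obtained by replacing pieces of $\pi$ that stay within distance $k$ of their starting points by graph geodesics. We may require that $\tilde\pi$ keep any $H/k$ prescribed vertices of $\pi$. If $u$ is on some line and $\pi$ stays in the forest of this line, we may require the same of $\tilde\pi$.
\end{lemma}

\begin{proof}
Cut $\pi$ at the prescribed vertices, and each time it reaches distance $k$ from the previous cut. There are at most $C(H+e)/k$ pieces. A piece whose endpoints are at distance $l$ costs at least $(\nu-\eta)l-\eta k$. Summing over the pieces bounds the length of $\tilde\pi$ as claimed.

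For the last assertion, consider the last visit of $\pi$ to line $k$ of the forest. The part of $\pi$ after this visit costs at least $(\nu-\eta)(H-k)-\eta k$. So the part before it has length at most $C(e+k+\eta H)$, and we leave it unchanged. The geodesics that replace the later pieces are too short to leave the forest.
\end{proof}

For $\eta^2k\geqslant1$, we consider the two statements
\begin{align*}
\mathsf{All}(k,\eta,B):&\quad\PP\big(Q\text{ is not $(k,\eta)$-accurate}\big)\leqslant\eta^Bk^{-2},\\
\mathsf{One}(k,\eta,B):&\quad\PP\big(D\leqslant k,\ |\dw(x,y)-\nu D|>\eta k\big)\leqslant\eta^Bk^{-2}.
\end{align*}
The factor $k^{-2}$ is the order of $\PP(D\geqslant k)$. Since \eqref{eq:lln} gives no control on $k$ in terms of $\eta$, we can afford to lose powers of $\eta$, but never powers of $k$.

\begin{lemma}\label{lem:reroot}
For every $B$ there is $B'$ such that, for small $\eta$, $\mathsf{One}(k,\eta,B')$ implies $\mathsf{All}(k,C\eta,B)$.
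\end{lemma}

\begin{proof}
We may take $B\geqslant1$. Set $\rho=\eta k$ and $R=k\eta^{-B}$. By \eqref{eq:holder} with $p$ large, the following holds outside an event of probability $\eta^Bk^{-2}/2$: we have $|T|\leqslant R^4$, and $h$ oscillates by at most $\rho/8$ on any $\eta\rho^4$ consecutive corners. Two corners of such a stretch are within distance $\rho/2$, as one sees by following their rays. So either $Q$ has diameter at most $\rho$, or every ball of radius $\rho$ contains at least $c\eta\rho^4$ vertices and as many edges.

Suppose in addition that some pair $u,v$ with $d(u,v)\leqslant k/2$ has $|\dw-\nu d|>C\rho$. If $C$ is large, we are in the second case, and every pair within distance $\rho$ of $(u,v)$ has $d\leqslant k$ and $|\dw-\nu d|>\rho$. Given the unrooted weighted map, $x$ and the root edge are uniform and independent. Hence the event in $\mathsf{One}$ has conditional probability at least $c\eta^2(\rho/R)^8$. For $B'$ large, the existence of such a pair $u,v$ thus has probability at most $\eta^Bk^{-2}/2$.

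If there is no such pair, then $Q$ is $(k,C\eta)$-accurate. For the upper bound on $\dw$, cut a $d$-geodesic into pieces of length $k/2$. For the lower bound, cut a $\dw$-geodesic in the same way.
\end{proof}

The next lemma restores the exponent $B$, at the price of a change of scale.

\begin{lemma}\label{lem:boost}
For every $B$ there is $C_B$ such that, for small $\eta$, $\mathsf{All}(k,\eta,13)$ implies $\mathsf{One}(k\eta^{-2},C_B\eta,B)$.
\end{lemma}

\begin{proof}
Set $m=k/\eta$ and $r=k\eta^{-2}$. Call a finite weighted forest \emph{admissible} if it is empty, or if it is the forest of a line in some $(k,\eta)$-accurate quadrangulation. In a forest of $z$ trees, let $\beta(z)$ be the probability that the forest of line $k$ is not admissible.

If we append at most $k^2$ trees, then with probability at least $c$ none of them reaches depth $k$. So $\beta(z')\geqslant c\beta(z)$ for $z'\in[z,z+k^2]$. Stopping $(Z_t)$ at its first visit to this interval and using Lemma~\ref{lem:gw}(ii), we get
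\[
\beta(z)\leqslant C\eta^{13}k^{-4}(z+k^2)^2\leqslant\eta^2\qquad\text{for }z\leqslant r^2/\eta .
\]
By Lemma~\ref{lem:gw}(i), the event that $D\leqslant r$ and $\max_tZ_t>r^2/\eta$ has probability at most $e^{-c/\eta}r^{-2}$. We discard it.

Let $i\geqslant1$ with $(i+1)m<D$, and consider the forest of line $im$, cut at depth $m$. Call $i$ \emph{regular} if, in this cut forest, every path from a root to depth $m$ costs at least $\nu m-C\eta m$, and some path from $\gamma(0)$ to $\gamma(m)$ costs at most $\nu m+C\eta m$. This event is in $\cF_{(i+1)m}$.

It holds as soon as the forest of line $im+k$ is admissible. For the first property, apply \eqref{eq:acc} to the part of the path after its last visit to that line. For the second, follow $\gamma$ during the first and last $Ck$ steps. In between, join points of $\gamma$ at distance $k$ by $\dw$-geodesics; these have length at most $\kappa k$, so they stay in the forest.

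There are at most $1/\eta$ values of $i$, and each is irregular with conditional probability at most $\eta^2$. So $N$ of them are irregular with probability at most $\eta^N\PP(Z_m\geqslant1)\leqslant2\eta^{N-2}r^{-2}$. Otherwise $|\dw(x,y)-\nu D|\leqslant C\eta r+CNm\leqslant CN\eta r$. We take $N=B+3$.
\end{proof}

\subsection{Improving the accuracy}

Fix $\varepsilon\in(0,1/4)$ and $C_1\geqslant10$. Let $\lambda$ be large, and let $k,m\geqslant1$, $\eta$ and $e$ satisfy
\begin{equation}\label{eq:param}
\lambda^{-C_1}\leqslant\eta\leqslant\lambda^{-10},\qquad\lambda^{15}(k+\eta^3m)\leqslant e\leqslant\eta m .
\end{equation}
One should think of $e$ as the error at scale $m$. Set
\[
K=\lambda^{1/100},\qquad r=Km,\qquad s=\lambda\eta m,\qquad\delta=\lambda^2s,\qquad W=K^\varepsilon m^2 .
\]
Let $\cA$ be the event that $Q$ is $(k,\eta)$-accurate and that, for all pairs of vertices,
\begin{equation}\label{eq:acc2}
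|\dw-\nu d|\leqslant k+e\sqrt{d/m}+e\,d/m .
\end{equation}

In a forest with more than $2W$ trees, keep the trees of index $|i|\leqslant W$, cut at depth $m$. Keep the edges from their corners of depth less than $m$ whose successors occur before the end of tree $W$. In this graph, let $X^\circ$ be the least cost of a path from root $0$ to depth $m$. Let $Y^\circ$ be the least cost of a path from a root of index $|i|\leqslant\delta^2$ to depth $m$. These costs are infinite if there is no such path. Let $X$ and $Y$ be their projections on the interval $[\nu m-3e,\nu m+3e]$. The laws of $X$ and $Y$ do not depend on the forest.

\begin{proposition}\label{prop:improve}
Fix $A>0$. Assume that $\lambda$ is large in terms of $A,\varepsilon,C_1,\kappa$, and that $\PP(\cA^c)\leqslant\lambda^{-1}m^{-2}$. Then
\begin{equation}\label{eq:XY}
0\leqslant E[X-Y]\leqslant C\lambda^{-1/4}e ,
\end{equation}
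and, with $\nu'=E[Y]/m$,
\begin{equation}\label{eq:improve}
\PP\big(\cA,\ D\leqslant r,\ |\dw(x,y)-\nu'D|>K^{1/2+\varepsilon}e\big)\leqslant\lambda^{-A}m^{-2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of \eqref{eq:XY}]
Clearly $Y\leqslant X$. We work in the forest of the first line of $T$ with more than $2W$ vertices. By Lemma~\ref{lem:gw}(ii), such a line exists with probability at least $c/W$. Conditionally on its existence, $\cA$ thus fails with probability at most $\lambda^{-1/2}$. At a further cost $O(\lambda^{-1/4})$ in probability, we assume the event of Lemma~\ref{lem:funnel} with $t=m$, and that of Lemma~\ref{lem:touch} with $j=m/\lambda$. It suffices to show that $X\leqslant Y+Ce'$ on these events, where $e'=\lambda^{-1/2}e$.

We may suppose that $Y^\circ\leqslant\nu m+3e$. Let $\pi$ realize $Y^\circ$. Lemma~\ref{lem:straight} turns $\pi$ into a path of the forest with slack at most $s$. By Lemma~\ref{lem:touch} and \eqref{eq:param}, some vertex $p$ of $\pi$ is within distance
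\[
k+C(\lambda+\lambda^{14}\eta^3m)\leqslant e'
\]
of $\gamma(a)$, for some $a\in[j,2j]$. By \eqref{eq:acc2}, the error $|\dw-\nu d|$ is at most $Ce'$ for pairs at distance $O(j)$. In particular, the part of $\pi$ before $p$ costs at least $\nu a-Ce'$.

We replace this part as follows. Follow $\gamma$ from root $0$ to depth $b=C'e'$, where $C'$ is a large constant, and then follow a $\dw$-geodesic of $Q$ to $p$. This costs at most $\nu a+Ce'$.

It remains to see that this path is allowed in the definition of $X^\circ$. Every vertex $w$ of the $\dw$-geodesic satisfies
\[
d(\gamma(b),w)+d(w,p)\leqslant d(\gamma(b),p)+Ce'\leqslant a-b+Ce',
\]
with $C$ independent of $C'$. So a graph geodesic from $\gamma(b)$ to $w$ has slack at most $Ce'\leqslant s$, and stays at depths in $(0,m)$ if $C'$ is large. By Lemma~\ref{lem:funnel}, the corners of $w$ lie in $J(m+3\lambda s)$, which only meets trees of index $|i|\leqslant W$. The path is thus allowed, and $X^\circ\leqslant Y^\circ+Ce'$.
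\end{proof}

\begin{proof}[Proof of \eqref{eq:improve}]
Since $|\nu'-\nu|\leqslant3e/m$, we may assume that $D>m$. This event is in $\cF_m$ and has probability $O(m^{-2})$. We call an event \emph{negligible} if its probability is $O(\lambda^{-A'}m^{-2})$ for every $A'$.

We use the lines $t_i=im$, $1\leqslant i\leqslant K$, and call \emph{strip $i$} the part of the map between lines $t_i$ and $t_{i+1}$. A line is \emph{thin} if $1\leqslant Z_{t_i}\leqslant2W$. By Lemma~\ref{lem:gw}(iii), there are at most $CK^\varepsilon$ thin lines, outside a negligible event. If $q$ is a vertex of a line that is not thin, we write $X(q)$ and $Y(q)$ for the variables computed in the forest of this line, with $q$ as root $0$.

\smallskip\noindent\emph{Upper bound.}
We define vertices $q_i$ of line $t_i$, starting from $q_1=\gamma(m)$. If line $t_i$ is not thin and $X^\circ(q_i)\leqslant\nu m+3e$, let $q_{i+1}$ be the endpoint of a path realizing $X^\circ(q_i)$. Otherwise, follow the ray of the first corner of $q_i$ down to the next line, or to $x$.

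On $\cA$, we have $\dw(q_i,q_{i+1})\leqslant X(q_i)$ if line $t_i$ is not thin, and $\dw(q_i,q_{i+1})\leqslant\nu m+3e$ in all cases. The vertex $q_i$ is $\cF_{t_i}$-measurable. So the variables $X(q_i)-E[X]$, over the lines that are not thin, are martingale increments bounded by $6e$. By Azuma's inequality and \eqref{eq:XY}, outside a negligible event,
\[
\dw(x,y)\leqslant\nu'D+\tfrac12K^{1/2+\varepsilon}e+CK\lambda^{-1/4}e+CK^\varepsilon e .
\]

\smallskip\noindent\emph{Lower bound.}
Apply Lemma~\ref{lem:cover} on every line $t_i$. Its exceptional events are negligible because $m/s\leqslant\lambda^{C_1}$. From now on, the ray of a center means the ray of its first corner. Let $\mathcal C_i$ consist of the centers of line $t_i$, and of the vertices of this line that lie on the rays of the centers of earlier lines. This set is $\cF_{t_i}$-measurable and has at most $5K^2$ elements.

Call line $t_i$ \emph{good} if it has more than $2W$ vertices and if, for each $q\in\mathcal C_i$ taken as root $0$, its forest satisfies the following two conditions.
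\begin{itemize}
\item The events of Lemma~\ref{lem:funnel} hold for $t=m$ and for $t=2m$.
\item The trees of its line $m$ that meet $J(3m)$ have index at most $W$ in absolute value.
\end{itemize}
This event is in $\cF_{t_{i+3}}$. By Lemma~\ref{lem:funnel} and \eqref{eq:margin}, a line with more than $2W$ vertices fails to be good with conditional probability at most $CK^2\lambda^{-1/4}\leqslant K^{-2}$. Treating the residues of $i$ modulo $3$ separately, we see that at most $CK^\varepsilon$ nonempty lines are not good, outside a negligible event.

Next, fix a center and follow its ray. Sum $Y(q)-\nu'm$ over the vertices $q$ at which this ray meets the lines $t_i$ that are not thin. By Azuma's inequality and a union bound over the centers, all partial sums are at least $-K^{1/2+\varepsilon/4}e$, outside a negligible event. The same argument gives the finer bound $-K^{\varepsilon/4}e\sqrt l$ for any $l$ consecutive terms.

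Let $\pi$ be a $\dw$-geodesic from $y$ to $x$. Let $\pi_i$ be its part between its last visit to line $t_i$ and its next visit to line $t_{i+1}$. These parts are edge-disjoint, and each costs at least $\nu m-3e$ on $\cA$. Lemma~\ref{lem:straight} gives a path $\tilde\pi$ of slack at most $C(k+\eta r)\leqslant s-2k$ that keeps the endpoints of all the $\pi_i$.

Suppose that line $t_i$ is good, and that the last visit of $\tilde\pi$ to it is within $\delta^2$ indices of some $q\in\mathcal C_i$. Let $q'\in\mathcal C_{i+1}$ be the vertex at which the ray of the first corner of $q$ meets line $t_{i+1}$. After this last visit, $\tilde\pi$ stays in the forest of line $t_i$. By Lemma~\ref{lem:funnel}(ii), all its visits to line $t_{i+1}$ are within $\delta^2$ indices of $q'$. In particular, this holds for the starting point of $\pi_{i+1}$.

Moreover, every vertex of $\pi_{i+1}$ is the endpoint of a path of slack at most $s$ in this forest, made of a part of $\tilde\pi$ and at most $k$ further steps. So its corners lie in $J(3m)$, and it belongs to a tree of line $t_{i+1}$ within $W$ indices of $q'$. If that line is not thin, it follows that $\pi_{i+1}$ costs at least $Y(q')$.

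Now consider a maximal run of consecutive good lines. Since $K^7s^2\leqslant\delta^2$, Lemma~\ref{lem:cover} provides a center $q$ as above on its first line. By induction, the costs of the subsequent $\pi_i$ in the run are bounded below by the values of $Y$ along the ray of this one center. There are at most $CK^\varepsilon$ runs, of total length at most $K$. By the Cauchy--Schwarz inequality, their deviations add up to at most $CK^{1/2+3\varepsilon/4}e$. Each of the $O(K^\varepsilon)$ remaining strips, and each end of $\pi$, contributes an error $O(e)$. Hence $\dw(x,y)\geqslant\nu'D-K^{1/2+\varepsilon}e$.
\end{proof}

\subsection{Iteration and proof of Theorem \ref{thm:rate}}\label{sec:iter}

Consider the statement
\begin{equation*}
(\mathrm E_\chi)\qquad\PP\big(\exists\,u,v:\ d(u,v)\leqslant r,\ |\dw(u,v)-\mu d(u,v)|>r^\chi\big)=O(r^{-A})\quad\text{for every }A .
\end{equation*}
We prove it for every $\chi>1/2$, in three steps.

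\paragraph{First step: initialization}
Take $\nu=\mu$. For fixed $\eta$ and $B$, the statement $\mathsf{One}(k,\eta,B)$ holds for all large $k$. Indeed, the sizes $|T|\geqslant Rk^4$ contribute $O(R^{-1/2}k^{-2})$ to the probability in question. An error larger than $\eta k$ requires $D\geqslant c\eta k$, so by \eqref{eq:holder} the sizes $|T|\leqslant k^4/R$ contribute at most $C_\eta R^{-1}k^{-2}$. The other sizes contribute $o(k^{-2})$ by \eqref{eq:lln}. By Lemma~\ref{lem:reroot}, $\mathsf{All}(k,\eta,B)$ also holds for all large $k$.

\paragraph{Second step: a polynomial rate}
Let $B_2$ be the exponent $B'$ that Lemma~\ref{lem:reroot} associates with $B=13$, and let $B_1=2B_2+6$. Assume $\mathsf{All}(k,\eta,B_1)$ for some $\nu$ and some small $\eta$. Apply Proposition~\ref{prop:improve} with
\[
\lambda=\eta^{-1/20},\qquad m=k\eta^{-2},\qquad e=\eta m,\qquad\varepsilon=1/10 .
\]
Here \eqref{eq:acc2} follows from \eqref{eq:acc}. We obtain $\mathsf{One}(r,\eta',B_2)$ with $\eta'=K^{-2/5}\eta=\eta^{1+1/5000}$, for a constant $\nu'$ such that $|\nu'-\nu|\leqslant3\eta$.

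Now apply Lemmas~\ref{lem:reroot}, \ref{lem:boost} and \ref{lem:reroot} in turn. For every $B$, and for $\eta$ small in terms of $B$, this gives $\mathsf{All}(r\eta'^{-2},\eta^{1+1/10000},B)$ for $\nu'$. We may take $B=B_1$ and repeat the argument.

Starting from the first step, we obtain sequences $k_i,\eta_i,\nu_i$ such that
\[
\eta_{i+1}=\eta_i^{1+1/10000},\qquad\eta_i^{-4}\leqslant k_{i+1}/k_i\leqslant\eta_i^{-5},\qquad|\nu_{i+1}-\nu_i|\leqslant3\eta_i .
\]
For each $B$, the statement $\mathsf{All}(k_i,\eta_i,B)$ holds for $\nu_i$ when $i$ is large. We have $\log k_i\asymp\log(1/\eta_i)$, and $\nu_i=\nu_\infty+O(\eta_i)$ for some $\nu_\infty$. Given a large $r$, use the largest $i$ with $k_i\leqslant r$. Then $\eta_i\leqslant r^{-c}$, and we get $(\mathrm E_\chi)$ for some $\chi<1$, with $\nu_\infty$ in place of $\mu$. By \eqref{eq:lln}, $\nu_\infty=\mu$.

\paragraph{Third step: the exponent $1/2$}
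Assume $(\mathrm E_\chi)$ for some $\chi\in(1/2,1)$. For large $m$, take $\nu=\mu$ and
\begin{equation}\label{eq:choice}
\lambda=m^{(1-\chi)/100},\qquad e=m^\chi,\qquad k=\lambda^{-16}e,\qquad\eta=k^{\chi-1}.
\end{equation}
Then $\eta\leqslant\lambda^{-42}$ and $e\leqslant\eta m$. Also
\[
\eta^3m\leqslant e\,m^{-(1-\chi)(3\chi-1)}\lambda^{24}\leqslant\lambda^{-26}e ,
\]
so \eqref{eq:param} holds. Summing $(\mathrm E_\chi)$ over the scales at least $k$, we see that $|\dw-\mu d|\leqslant(d\vee k)^\chi$ for all pairs, outside an event of probability $O(m^{-A})$ for every $A$. This bound implies $\cA$.

Apply Proposition~\ref{prop:improve} with $\varepsilon=(\chi-1/2)/2$, and define $\chi'$ by $r^{\chi'}=K^{1/2+\varepsilon}e$. Explicitly,
\[
\chi'=\chi-\frac{a\varepsilon}{1+a},\qquad a=\frac{1-\chi}{10^4}.
\]
By Lemma~\ref{lem:reroot}, for every $B$ and all large $m$, we have $\mathsf{All}(r,Cr^{\chi'-1},B)$ for a constant $\nu_m$ that tends to $\mu$. Since $\PP(r/2\leqslant D\leqslant r)\geqslant cr^{-2}$, comparing these statements for $m$ and $2m$ gives $|\nu_m-\nu_{2m}|\leqslant Cr^{\chi'-1}$. Summing over dyadic scales, we get $|\nu_m-\mu|\leqslant Cr^{\chi'-1}$. Thus $(\mathrm E_{\chi''})$ holds for every $\chi''>\chi'$.

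The gain $\chi-\chi'$ is continuous and positive on $(1/2,1)$. So $(\mathrm E_\chi)$ holds for all $\chi>1/2$. By \eqref{eq:holder}, the diameter of $Q_n$ is at most $n^{1/4+\varepsilon}$ with probability $1-O(n^{-A})$. As $\PP(|T|=n)\asymp n^{-3/2}$, Theorem~\ref{thm:rate} follows. \qed

\section{Proof of the central limit theorem}\label{sec:clt}

We work under $\PP_n$ and set $\cE=\dw(x,y)-\mu D$. Since $y$ is within distance $1$ of the root vertex, it is enough to study the pair $(D,\cE)$. We say that an event is \emph{overwhelming} if it fails with probability $O(n^{-A})$ for every $A$. Such a bound under $\PP$ implies the same bound under $\PP_n$.

We use the parameters \eqref{eq:choice} with $\chi=1/2+\varepsilon$, and the same $\varepsilon$ in the definition of $W$. In this section, the constants $c,C$ in exponents do not depend on $\varepsilon$, and we fix $\varepsilon$ small compared with them. Choose $m$ so that
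\begin{equation}\label{eq:range}
K^{1/4}m\leqslant n^{1/4}\leqslant K^{1/2}m .
\end{equation}
Then $K\geqslant n^c$, and $e\,n^{C\varepsilon}\leqslant n^{1/8-c}$. Comparing \eqref{eq:improve} with $(\mathrm E_\chi)$ on the event $r/2\leqslant D\leqslant r$, and using \eqref{eq:XY}, we get
\begin{equation}\label{eq:bias}
|E[X]-\mu m|+|E[Y]-\mu m|\leqslant CK^{-1/2+\varepsilon}e .
\end{equation}

\paragraph{First step: bounding $\cE$ by two sums}
Let $B_t=\{D>t+2m,\ \cN(t,s,t+2\lambda s)\geqslant2\}$. This event is in $\cF_{t+2m}$. By \eqref{eq:one}, there is a deterministic $t_0\in[m,2m)$ such that the lines $t_i=t_0+im$ satisfy
\[
\sum_i\PP(B_{t_i})\leqslant C\lambda^{-1/4}m^{-2}.
\]
A forest of $z$ trees has $N\geqslant1$ edges with probability
\[
\frac{z}{2N+z}\binom{2N+z}{N}2^{-2N-z}\leqslant\frac CN .
\]
So the $\PP_n$-probability that $B_{t_i}$ occurs, for some $i$ such that the forest of line $t_i+2m$ has at least $m^4$ edges, is at most
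\[
Cn^{3/2}m^{-4}\lambda^{-1/4}m^{-2}\leqslant CK^3\lambda^{-1/4}\leqslant n^{-c}.
\]
If this forest has fewer than $m^4$ edges, then overwhelmingly $D\leqslant t_i+mn^\varepsilon$, by \eqref{eq:holder}. Hence, with probability $1-O(n^{-c})$, we have $\cN(t_i,s,t_i+2\lambda s)=1$ for all nonempty lines but the last $O(n^\varepsilon)$.

Let $I$ be the set of $i$ such that $Z_{t_i}>2W$. By Lemma~\ref{lem:gw}(iii), applied for dyadic values of $u$, we have overwhelmingly
\begin{equation}\label{eq:sumZ}
|I|=D/m+O(n^{C\varepsilon}),\qquad\sum_{i\in I}\sqrt{W/Z_{t_i}}\leqslant n^{C\varepsilon}.
\end{equation}
Define vertices $q_i$ as in the upper bound of Proposition~\ref{prop:improve}, starting from $\gamma(t_0)$, and set
\[
S^-=\sum_{i\in I}\big(Y(\gamma(t_i))-\mu m\big),\qquad S^+=\sum_{i\in I}\big(X(q_i)-\mu m\big).
\]

By Theorem~\ref{thm:rate}, the vertices of a $\dw$-geodesic from $y$ to $x$ overwhelmingly have slack at most $s$. Suppose that $i\in I$, and that the count $\cN$ above equals $1$ for both $t_i$ and $t_{i+1}$. By \eqref{eq:margin}, overwhelmingly, the crossing of strip $i$ then starts within $\delta^2$ indices of $\gamma(t_i)$, and is allowed in the definition of $Y^\circ(\gamma(t_i))$. So it costs at least $Y(\gamma(t_i))$. Each of the $O(n^{C\varepsilon})$ other strips contributes an error $O(e)$. The upper bound is obtained as in Proposition~\ref{prop:improve}. Thus, with probability $1-O(n^{-c})$,
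\begin{equation}\label{eq:sandwich}
S^--n^{1/8-c}\leqslant\cE\leqslant S^++n^{1/8-c}.
\end{equation}

\paragraph{Second step: conditional independence}
The trees of line $t_i$, cut at depth $m$ and equipped with their weights, form a finite sequence. Let $\mathcal G$ be generated by $\cF_{t_0}$ and by all these sequences \emph{without their order}. Both $|T|$ and $D$ are $\mathcal G$-measurable. Given $\mathcal G$, the orders of the different sequences are independent and uniform. This holds under $\PP$, and hence under $\PP_n$.

The index of $q_i$ only depends on the earlier strips. So, given $\mathcal G$, the terms of $S^+$ are independent, and so are those of $S^-$. Each term is a fixed function, bounded by $3e$, of a uniform ordered sample of $2W+1$ trees among $Z_{t_i}$.

Under $\PP(\,\cdot\mid\cF_{t_i})$, the first and second moments of the $i$-th term given $\mathcal G$ are therefore $U$-statistics of order $2W+1$ in $Z_{t_i}$ i.i.d.\ variables. We apply Hoeffding's inequality for $U$-statistics \cite[Section~5]{Ho}. Overwhelmingly, these moments differ from their expectations by at most $n^\varepsilon e\sqrt{W/Z_{t_i}}$ and $n^\varepsilon e^2\sqrt{W/Z_{t_i}}$ respectively.

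Let $v_m=E[(Y-\mu m)^2]/m$. Combine these bounds with \eqref{eq:range}, \eqref{eq:bias}, \eqref{eq:sumZ} and $D\leqslant n^{1/4+\varepsilon}$. We obtain, overwhelmingly,
\begin{equation}\label{eq:moments}
\EE_n[S^\pm\mid\mathcal G]=O(n^{1/8-c}),\qquad\mathrm{Var}(S^-\mid\mathcal G)=v_mD+O(n^{1/4-c}).
\end{equation}

\paragraph{Third step: identification of the limit}
The variables $\cE$, $S^-$ and $S^+$ are bounded by a power of $n$. They are overwhelmingly $O(n^{1/8+C\varepsilon})$, by Theorem~\ref{thm:rate} and Hoeffding's inequality. By \eqref{eq:moments}, $\EE_n[S^+-S^-]=O(n^{1/8-c})$. Together with \eqref{eq:sandwich}, this shows that $\cE-S^-$ is $O(n^{1/8-c})$ in $L^1$, and then in $L^2$, with a smaller $c$.

Recall from \cite{CS,LGM} that $(9/8n)^{1/4}D$ converges in distribution to $\Delta>0$. With \eqref{eq:holder}, this gives $\EE_n[D]\asymp n^{1/4}$. Therefore
\[
\sigma_n^2:=\frac{\EE_n[\cE^2]}{\EE_n[D]}=v_m+O(n^{-c}).
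\]
A single $m$ satisfies \eqref{eq:range} for all sizes between $n$ and $2n$. So $|\sigma_n^2-\sigma_{n'}^2|=O(n^{-c})$ for $n\leqslant n'\leqslant2n$. It follows that $\sigma_n^2=\sigma^2+O(n^{-c})$ for some $\sigma\in[0,\infty)$, and that $v_m\to\sigma^2$.

Given $\mathcal G$, the variable $n^{-1/8}S^-$ is a sum of independent, uniformly small terms. Its conditional mean is $o(1)$, and its conditional variance is $\sigma^2n^{-1/4}D+o(1)$, in probability. Since $D$ is $\mathcal G$-measurable, Lindeberg's theorem gives the joint convergence in Theorem~\ref{thm:clt}.

\section{Proof of the positivity of the variance}\label{sec:pos}

It remains to show that $\sigma>0$ when the weights are not constant. We follow the approach of Newman and Piza \cite{NP}: we exhibit a linear number of disjoint sets of edges, each with an influence bounded from below. This requires locating optimal paths at the microscopic scale.

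We work under $\PP$. A path from $y$ to $x$ is \emph{near-optimal} if its cost is at most $\dw(x,y)+1$. Let $L(t,\delta)$ be the event that the last visit of every near-optimal path to line $t$ has index $|i|\leqslant\delta^2$.

\begin{lemma}\label{lem:local}
For every $\theta>0$, there is $\delta_0$ such that, for all large $r$,
\[
\sum_{t=r}^{2r}\PP\big(D\geqslant3r,\ L(t,\delta_0)^c\big)\leqslant\theta/r .
\]
\end{lemma}

\begin{proof}
For large $\delta$, set
\[
\lambda=\delta^{0.01},\qquad j=\delta^{1.2},\qquad k=\delta^{0.7},\qquad\eta=\delta^{-0.3},\qquad W=\delta^{2.5}.
\]
We claim that, for $t\in[r/2,5r/2]$ and $\delta\leqslant r^{2/3}$, the implication
\begin{equation}\label{eq:descent}
L(t-j,\delta)\cap L(t+3j,\delta)\ \Longrightarrow\ L(t,\delta^{0.95})
\end{equation}
holds on $\{D\geqslant3r\}$, outside an event of probability $C\delta^{-c}r^{-2}$. We will use a bounded number of lines at distance $O(j)$ from line $t$. Each is nonempty with probability $O(r^{-2})$. Each has at most $2W$ vertices while $D\geqslant3r$ with probability $O(Wr^{-4})=O(r^{-7/3})$. So we may assume any fixed number of events that depend on $2W+1$ trees of these lines and have probability $1-O(\delta^{-c})$.

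We first check that we may assume \eqref{eq:acc}, with $\nu=\mu$, for all pairs within distance $Cj$ of $\gamma(t)$. This property only involves a ball of radius $C'j$. The vertices of this ball are reached from $\gamma(t-2C'j)$ by paths of slack $O(j)$ in the forest of line $t-2C'j$. By Lemma~\ref{lem:funnel}, up to probability $O(\delta^{-c})$, the property is decided by the trees of index $|i|\leqslant W$ of this forest. We may thus evaluate its probability in the forest of the first line of $T$ with more than $2W$ vertices. That line exists with probability at least $c/W$, so $(\mathrm E_{4/7})$ shows that the probability is $1-O(\delta^{-c})$.

We may also assume that the vertices of index $|i|\leqslant\delta^2$ on lines $t-j$ and $t+3j$ are within distance $2\lambda\delta$ of $\gamma(t-j)$ and $\gamma(t+3j)$ respectively. Indeed, their rays merge within $\lambda\delta$ steps with probability $1-O(\lambda^{-2})$.

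Assume the left-hand side of \eqref{eq:descent}. Let $\pi$ be the part of a near-optimal path between its last visits to lines $t-j$ and $t+3j$. It has length $O(j)$ and costs at most $4\mu j+C\lambda\delta$. Lemma~\ref{lem:straight} turns it into a path of slack $C\lambda\delta$ in the forest of line $t-j$. Apply Lemma~\ref{lem:touch} twice, with $j/3$ and $4j/3$ in place of $j$. We find vertices $p^-,p^+$ of $\pi$ within distance $C\delta^{0.72}$ of $\gamma(a^-)$ and $\gamma(a^+)$, where
\[
t-2j/3\leqslant a^-\leqslant t-j/3,\qquad a^+\geqslant t+j/3 .
\]
The last visit $w$ to line $t$ occurs between $p^-$ and $p^+$. By near-optimality and \eqref{eq:acc},
\[
d(p^-,w)+d(w,p^+)\leqslant d(p^-,p^+)+C\eta j .
\]
So $w$ is reached from $\gamma(t-j)$, through $\gamma(a^-)$ and $p^-$, by a path of the forest with slack at most $C\delta^{0.9}$. By Lemma~\ref{lem:funnel}(ii), its index is at most $(C\lambda^2\delta^{0.9})^2\leqslant(\delta^{0.95})^2$ in absolute value. This proves \eqref{eq:descent}.

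Let $\delta_{l+1}=\delta_l^{1/0.95}$, and let $M$ be the first index with $\delta_M\geqslant r^{0.6}$. Then $2^M$ is at most a power of $\log r$. By $(\mathrm E_\chi)$, outside an event of probability $O(r^{-2-c})$, we have $D\leqslant r^{1.01}$ and all vertices of near-optimal paths have slack at most $r^{0.55}$. Using \eqref{eq:one} and \eqref{eq:margin} with $s=r^{0.55}$ and $\lambda=r^{0.02}$, we get
\[
\sum_{t=r/2}^{5r/2}\PP\big(D\geqslant3r,\ L(t,\delta_M)^c\big)=O(r^{-1-c}).
\]
When we iterate \eqref{eq:descent}, the scale $\delta_l$ involves at most $2^l$ translates of $t$, all by $O(r^{0.8})$. The sum in the statement is therefore at most
\[
\frac Cr\sum_{l\geqslant1}2^l\delta_l^{-c}+C2^Mr^{-1-c},
\]
which is at most $\theta/r$ if $\delta_0$, and then $r$, are large.
\end{proof}

By Lemma~\ref{lem:gw} and \eqref{eq:holder}, we can fix $R$ so that the event $H=\{D\geqslant3r,\ r^4/R\leqslant|T|\leqslant Rr^4\}$ has probability at least $cr^{-2}$. Let $\Lambda_t$ be the set of edges of the forest of line $t$ that are incident to a root of index $|i|\leqslant\delta_0^2$. These edges are drawn from corners of the trees of those roots, so $|\Lambda_t|$ is tight given $Z_t\geqslant1$. The sets $\Lambda_t$, for even $t$, are disjoint.

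From now on, conditioning on $T$ means conditioning on the labeled tree without its weights. Call an even $t\in[r,2r]$ \emph{useful} if $|\Lambda_t|\leqslant N$ and $\PP(L(t,\delta_0)\mid T)\geqslant1/2$. Take $\theta$ small in Lemma~\ref{lem:local}, and then $N$ large. We obtain
\begin{equation}\label{eq:useful}
\EE\big[\#\{t\text{ useful}\};H\big]\geqslant c/r .
\end{equation}

Fix $T$ and a useful $t$. Let $a$ be the minimum of the support of the weights. Choose $b\in(0,1]$ such that a weight is at least $a+b$ with positive probability. Let $\tau$ be the value of $\dw(x,y)$ when all weights in $\Lambda_t$ are set to $a$, and let $\tau'$ be the least cost of a path from $y$ to $x$ that avoids $\Lambda_t$. Both only depend on the weights outside $\Lambda_t$. On $L(t,\delta_0)$, every near-optimal path uses $\Lambda_t$. Hence $\tau'\geqslant\tau+1$ with probability at least $1/2$.

Now condition on the weights in $\Lambda_t$. If they are all at least $a+b$, the conditional mean of $\dw(x,y)-\tau$ is at least $b/2$. If they are all at most $a+b/(4N)$, it is at most $b/4$. Both cases have probability bounded from below. So the conditional mean of $\dw(x,y)$, given the weights in $\Lambda_t$, has variance at least $c$.

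For different $t$, these conditional means are projections on independent variables. Thus $\mathrm{Var}(\dw(x,y)\mid T)\geqslant c\,\#\{t\text{ useful}\}$. Since $D$ is a function of $T$, \eqref{eq:useful} gives
\[
\frac cr\leqslant\EE[\cE^2;H]\leqslant C\sum_{n=r^4/R}^{Rr^4}n^{-3/2}\,n^{1/4}\sigma_n^2\leqslant\frac Cr\,\big(\sigma^2+o(1)\big).
\]
Therefore $\sigma>0$, and the proof of Theorem~\ref{thm:clt} is complete. \qed

\end{document}
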